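\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand\Ent{\operatorname{Ent}}
\newcommand\D{{\mathcal D}}
\newcommand\A{{\mathcal A}}
\newcommand\E{{\mathbb E}}
\newcommand\Pb{{\mathbb P}}
\newcommand\1{{\mathbf 1}}

\title[Transport-entropy inequalities for restricted permutations]
{Transport-entropy inequalities\\ for permutations restricted to a sparse expander}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a uniformly random perfect matching of a sparse regular bipartite expander satisfies Talagrand's convex hull inequality, and the corresponding weak transport-entropy inequality, with a polylogarithmic constant. The degree may be as small as a power of $\log n$, and no symmetry is assumed. More generally, the result holds for permutations weighted by a doubly stochastic matrix with small entries and a spectral gap. It follows from a logarithmic Sobolev inequality for the walk of a single monomer, which also shows that this walk mixes in nearly linear time. The proof reveals the matching through a noisy observation that contracts random stars of the graph. The conditional law is then again a random matching, on a smaller expander whose degree has not collapsed.
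\end{abstract}

\maketitle

\section{Introduction}

Let $S_n$ be the symmetric group and $\mu_o$ its uniform law. Maurey \cite{Mau79} proved that functions on $S_n$ which are Lipschitz for the Hamming distance have Gaussian tails at scale $\sqrt n$. Talagrand found a stronger inequality, in which $n$ does not appear. For $B\subset S_n$, let $\mathcal P(B)$ be the set of probability measures on $B$, and put
\[
h(\sigma,B):=\inf_{p\in\mathcal P(B)}\sum_{i=1}^n\Big(\int\1_{\sigma(i)\ne\tau(i)}\,dp(\tau)\Big)^2 .
\]

\begin{theorem}[\cite{Tal95}]\label{tal}
For every nonempty $B\subset S_n$, one has $\int e^{h(\sigma,B)/16}\,d\mu_o(\sigma)\le 1/\mu_o(B)$.
\end{theorem}

McDiarmid \cite{McD02} and Luczak and McDiarmid \cite{LM03} extended this to products of symmetric groups and to locally acting groups. Samson \cite{Sam17} derived these results, and their analogues for Ewens distributions, from transport-entropy inequalities. He used the relative entropy $H(\nu|\mu)$ and the weak transport cost
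\[
\widehat T_2(\nu_2|\nu_1):=\inf\int\sum_{i=1}^n\Big(\int\1_{\sigma(i)\ne\tau(i)}\,dp_\sigma(\tau)\Big)^2d\nu_1(\sigma),
\]
where the infimum runs over the kernels $(p_\sigma)$ that carry $\nu_1$ to $\nu_2$. Costs of this kind go back to Marton \cite{Mar96}; see \cite{GRST17}.

In these examples a permutation is built from independent choices, and a wrong value can be repaired by changing a bounded number of others. Both features are lost as soon as positions are restricted or weighted. For a nonnegative matrix $A=(a_{ij})$, consider
\[
\mu_A(\sigma):=\frac1{\operatorname{per}A}\prod_{i=1}^na_{i\sigma(i)},\qquad\sigma\in S_n .
\]
Rescaling rows and columns does not change $\mu_A$, and we take $A$ doubly stochastic. If $dA$ is the biadjacency matrix of a $d$-regular bipartite graph, then $\mu_A$ is the uniform law on its perfect matchings.

The usual martingale argument meets an obstacle when $d$ is small. After all but $n/d$ values of $\sigma$ have been revealed in random order, the remaining graph has bounded average degree and is no longer an expander. The unrevealed values can be neglected at scale $\sqrt n$ only if $d\ge\sqrt n$. Granet and Joos \cite{GJ23} obtained edge probabilities and Poisson limits for expanders of linear degree. We know of no analogue of Maurey's or Talagrand's theorem for sparse expanders.

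Our main result provides one, together with a bound for the following Markov chain. Fix a row $u$, and let $\mu_A^u$ be the law on $S_n$ proportional to $\prod_{i\ne u}a_{i\sigma(i)}$. It describes a matching that misses the row $u$ and one column, the \emph{hole} $\sigma(u)$. The \emph{monomer walk} moves the row $i$ into the hole at rate $a_{i\sigma(u)}$, and is reversible for $\mu_A^u$. We write $\|\cdot\|$ for the operator norm and $J$ for a constant matrix with row sums $1$.

\begin{theorem}\label{main}
There is a universal constant $C_0$ with the following property. Let $A$ be a doubly stochastic matrix of order $n\ge3$ with $\lambda:=\|A-J\|<1$. Put
\[
K:=\frac{\log n}{1-\lambda},
\]
and let $j\ge1$ be the smallest integer with $\lambda^{2^j}\le1/K$. Assume that all nonzero entries of $A$ lie in $[n^{-10},K^{-C_0j}]$.
\begin{enumerate}
\item[(a)] For all $\nu_1,\nu_2\in\mathcal P(S_n)$,
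\begin{equation}\label{transport}
\widehat T_2(\nu_2|\nu_1)\le K^{C_0}\big(H(\nu_1|\mu_A)+H(\nu_2|\mu_A)\big),
\end{equation}
and for all $B\subset S_n$ of positive measure,
\begin{equation}\label{hull}
\int\exp\big(K^{-C_0}h(\sigma,B)\big)\,d\mu_A(\sigma)\le\frac1{\mu_A(B)} .
\end{equation}
\item[(b)] For every row $u$ and every $f:S_n\to\mathbb R$,
\[
\Ent_{\mu_A^u}(f^2)\le K^{C_0}\,n\int\sum_{i\ne u}a_{i\sigma(u)}\big(f(\sigma)-f(\sigma\circ(u\,i))\big)^2d\mu^u_A(\sigma).
\]
\end{enumerate}
\end{theorem}

\textbf{Comments:}
\begin{itemize}
\item For a $d$-regular bipartite graph the hypothesis reads $d\ge K^{C_0j}$. If $\lambda\le1/\log n$, it holds for $d\ge(\log n)^C$. If $\lambda$ is only bounded away from $1$, it holds for $d\ge(\log n)^{C\log\log\log n}$ and $n$ large. In both cases the constant $K^{C_0}$ is a power of $\log n$. By Bernstein's inequalities and Lemma \ref{scale} below, the theorem also applies with high probability to the binomial random bipartite graph of average degree at least $(\log n)^C$.

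\item Some expansion is necessary. Split the rows and the columns into $n/d$ cyclically ordered classes of odd size $d$, and join row class $i$ to column classes $i$ and $i+1$. The number $s$ of rows of class $i$ matched into class $i$ does not depend on $i$. The sets $\{s<d/2\}$ and $\{s>d/2\}$ have measure $1/2$ and are at Hamming distance at least $n/d$. The constant in \eqref{hull} is therefore at least of order $n/d^2$.

\item By \cite{DS96}, part (b) implies that the monomer walk mixes in time $nK^{C}$ from any initial state. This is optimal up to the factor $K^C$. Chains of this type were introduced by Broder and analysed by Jerrum and Sinclair \cite{JS89}, whose bound gives polynomial mixing on expanders; see \cite{ENO21}. Chen, Guo, Vigoda and Yang \cite{CGVY26} use a chain anchored at a fixed row in their $\widetilde O(n^3)$ algorithm for general permanents. Miao and Yin \cite{MY26} obtain nearly linear bounds for the monomer-dimer model at fixed activity, which does not include perfect matchings.

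\item The proof follows the entropy along a martingale of conditional laws, as in \cite{LY98} and in the localization schemes of Chen and Eldan \cite{CE22}. Bounding the increments by flows is the method of \cite{CFJMYZ25}. Alternating paths produced by random walks appear in \cite{GKK13,GJ23}, and the contraction of vertices of degree two is the reduction of Karp and Sipser \cite{KS81}. The main new ingredient is the observation process of Section \ref{secstars}. It reduces the number of vertices while keeping almost all edges of the surviving rows.

\item We do not know whether $K^{C_0}$ can be replaced in (a) by a constant depending only on $\lambda$, nor whether the theorem holds for bounded degrees. No attempt is made to optimize the exponents.
\end{itemize}

As usual, \eqref{hull} gives deviation bounds for configuration functions.

\begin{corollary}\label{cor}
Let $A$ be as in Theorem \ref{main}. Suppose that $g:S_n\to\mathbb R$ and $\alpha:S_n\to\mathbb R_+^n$ satisfy
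\[
g(\tau)-g(\sigma)\le\sum_i\alpha_i(\tau)\1_{\tau(i)\ne\sigma(i)}\qquad\text{for all }\sigma,\tau .
\]
\begin{enumerate}
\item[(a)] If $\|\alpha\|_2\le1$ and $M$ is a median of $g$, then $\mu_A(|g-M|\ge t)\le4\exp(-t^2/K^{C_0})$ for all $t>0$.
\item[(b)] If $\|\alpha\|_2^2\le rg$, then for all $s,t>0$,
\[
\mu_A(g\le s)\,\mu_A(g\ge s+t)\le\exp\Big(-\frac{t^2}{K^{C_0}r(s+t)}\Big).
\]
\end{enumerate}
\end{corollary}

Part (a) contains Maurey's inequality, at scale $\sqrt{nK^{C_0}}$, and applies to convex $1$-Lipschitz functions of $(x_{\sigma(1)},\dots,x_{\sigma(n)})$ for $x\in[0,1]^n$. Part (b) applies to the length of the longest increasing subsequence, with $r=1$, and to the number of cycles of length $r$.

\begin{proof}[Proof of Corollary \ref{cor}]
For $B=\{g\le s\}$, the Cauchy--Schwarz inequality gives $g(\tau)-s\le\|\alpha(\tau)\|_2\sqrt{h(\tau,B)}$. Apply \eqref{hull} and Markov's inequality. For (a), take $s=M$ and $s=M-t$.
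\end{proof}

\section{Proof of Theorem \ref{main}}

The letter $C$ and the constants implied by $O(\cdot)$ and $\asymp$ are universal. The hypothesis forces $n\ge(\log n)^{C_0}$, so we may assume that $n$ is large. The parameter $L$ used below is also assumed to exceed a universal constant.

For a finite measure $\pi$ and $F\ge0$, let
\[
\Ent_\pi(F):=\inf_{c>0}\int\psi(F,c)\,d\pi,\qquad\psi(x,c):=x\log(x/c)-x+c .
\]
The infimum is attained at the average of $F$. The entropy is homogeneous and increasing in $\pi$, and
\begin{equation}\label{psi}
(\sqrt x-\sqrt c)^2\le\psi(x,c)\le C\big(1+\log_+(x/c)\big)(\sqrt x-\sqrt c)^2 .
\end{equation}
In logarithmic Sobolev inequalities it suffices to consider $f>0$.

The induction requires parallel edges. A \emph{network} $G$ is a bipartite multigraph with a set $W$ of $m-1$ rows, a set $V$ of $m\le n$ columns, and edge weights $a_e>0$. The smallest weight is $a_*(G)$. An edge $e$ joins the row $w(e)$ to the column $v(e)$. The entry $a_{wv}$ of the \emph{matrix} of $G$ is the total weight of the edges from $w$ to $v$. The network is \emph{balanced} if the row sums are $1$ and the column sums are $1-1/m$. In that case $\lambda(G):=\|(a_{wv})-J\|$ is the second singular value $s_2$ of its matrix.

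A \emph{configuration} is a matching $X=(X_w)_{w\in W}$ covering all rows. Its hole is denoted by $o=o(X)$. If $v(e)=o$, then $X^e$ is obtained by moving the row $w(e)$ to the edge $e$. Put
\[
\pi_G(X):=\prod_wa_{X_w},\qquad
\D_G(f):=\sum_X\ \sum_{e:\,v(e)=o(X)}\pi_G(X)\,a_e\,\big(f(X)-f(X^e)\big)^2 .
\]
A move and its reverse have the same \emph{conductance} $\pi_G(X)a_e$. Let $\Lambda(G)$ be the best constant in
\[
\Ent_{\pi_G}(f^2)\le\Lambda(G)\,m\,\D_G(f).
\]
Suppose that $G'$ is obtained from $G$ by dividing all weights by $\theta$ and multiplying rows and columns by factors in $[1/2,2]$. Then $\pi_{G'}/\pi_G$ depends only on the hole, and for some number $Z$,
\begin{equation}\label{gauge}
\pi_{G'}\asymp Z\pi_G,\qquad\D_{G'}\asymp Z\theta^{-1}\D_G .
\end{equation}

The next three lemmas are proved in the Appendix. For results like the first one, see \cite{KLR21}.

\begin{lemma}\label{scale}
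Let a nonnegative $(m-1)\times m$ matrix have row and column sums in $[1-\xi,1+\xi]$, and $s_2\le1-(\log m)/L$. If $1/m\le\xi\le L^{-3}$, it becomes balanced after multiplying rows and columns by factors $1+O(\xi L)$. Under the same conditions a square matrix can be made doubly stochastic.
\end{lemma}

\begin{lemma}\label{walk}
Let $P$ be doubly stochastic of order $m$, with entries at most $\eta$. Let $k$ be a multiple of $3$ such that the entries of $P^{k/3}$ are at most $2/m$. Give the walk $\mathbf y=(y_0,\dots,y_k)$ the weight $P(\mathbf y)=\prod_iP(y_{i-1},y_i)$. Let $Z$ be a set of states and $x,y\notin Z$.
\begin{enumerate}
\item The walks from $x$ that meet $Z$ or repeat a state have total weight at most $k(k+|Z|)\eta$.
\item The walks from $x$ to $y$ that meet $Z$, or have a repetition other than $y_0=y_k$, have total weight at most $2k(k+|Z|)\eta/m$.
\end{enumerate}
\end{lemma}

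\begin{lemma}\label{crude}
If $G$ is balanced, $m$ is large, $\lambda(G)\le1/2$ and $a_*(G)\ge n^{-14}$, then $\Lambda(G)\le e^{m^4}\log n$.
\end{lemma}

The main work lies in two propositions. The first bounds the information carried by single rows, and is used to prove the second.

\begin{proposition}\label{marg}
Let $G$ be balanced, with $\lambda(G)\le1-(\log m)/L$, $a_*(G)\ge n^{-14}$ and matrix entries at most $L^{-10}$. Then for $f>0$,
\[
\sum_{w\in W}\Ent_{\pi_G}\big(\E[f^2\mid X_w,o]\big)\le C\log n\,\Big(L^4m\,\D_G(f)+e^{-2L}\Ent_{\pi_G}(f^2)\Big).
\]
\end{proposition}

To measure how small the entries are, we use a norm that behaves well when columns are merged:
\[
N_L(x):=\min_{x=b+c}\big(L^{11}\|b\|_2+\|c\|_1\big),\qquad\eta_L(G):=\max_wN_L\big((a_{wv})_v\big).
\]
This norm is increasing in $L$ and in each $|x_v|$, and $\|x\|_2\le N_L(x)\le\|x\|_1$.

\begin{proposition}\label{step}
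Let $L\ge\log\log n$. Let $G$ be balanced, with $a_*(G)\ge n^{-13}$ and
\[
\lambda:=\lambda(G)\le1-(\log m)/L,\qquad\eta:=\eta_L(G)\le L^{-300}.
\]
Then
\[
\Lambda(G)\le L^{36}\log n+\sup_{G'}\sqrt{m'/m}\ \Lambda(G').
\]
The supremum runs over balanced networks $G'$ with $m'\le m/e$ columns such that $a_*(G')\ge(m'/m)^2a_*(G)$ and
\begin{align}
\lambda(G')&\le\min\big\{\lambda^2+L^{-4},\ (1+L^{-8})\lambda+L^{-39}\big\},\label{newl}\\
\eta_L(G')&\le(1+L^{-8}+2L^{30}\lambda)\,\eta+L^{42}m^{-1/2}.\label{newe}
\end{align}
\end{proposition}

\begin{proof}[Proof of (b) in Theorem \ref{main}]
Delete the row $u$ and balance the matrix by Lemma \ref{scale}. By \eqref{gauge} it suffices to show that the resulting network $G_0$ satisfies $\Lambda(G_0)\le K^{362}$. We iterate Proposition \ref{step} and consider any sequence $G_0,G_1,\dots$ that it allows. The condition on $a_*$ always holds, since $a_*(G_i)\ge(m_i/n)^2n^{-10}/2$.

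For the first $j+6$ steps take $L=K^{10}$. Initially $\eta_L(G_0)\le2L^{11}K^{-C_0j/2}$. Since $\eta\ge m^{-1/2}$, each step multiplies $\eta_L$ by at most $L^{43}$. Hence $\eta_L(G_i)\le L^{-300}$ for $i\le j+6$, if $C_0$ is large. Induction with the first bound in \eqref{newl} gives
\[
\lambda(G_i)\le\lambda^{2^i}+3^{i+1}K^{-40}.
\]
As $2^j\le2K^2$, the last term is $O(K^{-36})$. So the gap condition is preserved, and $\lambda(G_{j+6})\le(4K)^{-33}$.

From then on, take $L=L(m):=2\log(m\log n)\le4K$ for a network with $m$ columns. The conditions
\begin{equation}\label{inv}
\lambda(G)\le L^{-33},\qquad\eta_L(G)\le L^{-300}
\end{equation}
hold for $G_{j+6}$. While $m\ge L^{700}$, \eqref{newl} and \eqref{newe} show that one step increases these bounds by a factor at most $1+L^{-2}$. Since $L(m')\le L(m)-2$, the conditions \eqref{inv} are preserved.

Stop when $m<L(m)^{700}$. Then $m\le(3\log\log n)^{700}$, while $m\ge L^{300}$ by \eqref{inv}. Lemma \ref{crude} gives $\sqrt{m/n}\,\Lambda(G)\le1$ for this last network. Summing the geometric series, we get $\Lambda(G_0)\le3K^{360}\log n+1$.
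\end{proof}

\begin{proof}[Proof of (a) in Theorem \ref{main}]
We first transfer (b) to $\mu_A$ by closing the hole along a random path. Let $k=3\lceil2K\rceil$, and put
\[
\pi(\sigma)=\prod_ia_{i\sigma(i)},\qquad\pi_u(Y)=\prod_{i\ne u}a_{iY(i)},\qquad P_Y(w,w')=a_{w'Y(w)} .
\]
For every permutation $Y$, the matrix $P_Y$ is doubly stochastic, and the entries of $P_Y^t$ are within $n^{-2}$ of $1/n$ for $t\ge k/3$.

Given distinct rows $w_0=u,w_1,\dots,w_{k-1}$, move $w_1,\dots,w_{k-1}$ successively into the hole. If this turns $Y$ into $Y'$, set $T_u(Y,Y')=\prod_{i<k}P_Y(w_{i-1},w_i)$; for all other pairs set $T_u=0$. By reversibility,
\[
\Xi_u(\sigma,Y):=\pi(\sigma)T_u(\sigma,Y)=\pi_u(Y)\,T_u(Y,\sigma)\,a_{u\sigma(u)} .
\]
The product of the last two factors is the $P_Y$-weight of a cycle of length $k$ through $u$. By Lemma \ref{walk}, the first marginal of $\Xi_u$ lies between $\pi/2$ and $\pi$, and the second between $\pi_u/(2n)$ and $2\pi_u/n$.

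Let $R_u(Y,\cdot)$ be the conditional law of $\sigma$ given $Y$ under $\Xi_u$. Its atoms have mass at least $n^{-10k}$. Put $\tilde f=(R_uf^2)^{1/2}$. The chain rule for entropy and \eqref{psi} give
\begin{multline*}
\Ent_\pi(f^2)\le\frac4n\Ent_{\pi_u}(\tilde f^2)\\
+\frac{Ck\log n}n\sum_{Y,\sigma,\sigma'}\pi_u(Y)R_u(Y,\sigma)R_u(Y,\sigma')\big(f(\sigma)-f(\sigma')\big)^2 .
\end{multline*}
Apply (b) to $\tilde f$, bound its increments by Minkowski's inequality, and average over $u$. Let $Q_u(Y,Y')$ be the jump rates of the monomer walk, completed by $Q_u(Y,Y)=1$. We obtain
\begin{equation}\label{lsi}
\Ent_{\mu_A}(f^2)\le K^{363}\sum_{\sigma,\sigma'}\mu_A(\sigma)q(\sigma,\sigma')\big(f(\sigma)-f(\sigma')\big)^2,
\end{equation}
with the reversible rates $q$ defined by
\[
\pi(\sigma)q(\sigma,\sigma')=\frac1n\sum_{u,Y,Y'}\pi_u(Y)Q_u(Y,Y')R_u(Y,\sigma)R_u(Y',\sigma').
\]
A jump changes at most $2k+1$ values. We claim that for all $\sigma$ and $i$,
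\begin{equation}\label{flux}
\sum_{\sigma'}q(\sigma,\sigma')\1_{\sigma'(i)\ne\sigma(i)}\le Ck^3 .
\end{equation}

Indeed, $q\le2\sum_uT_uQ_uR_u$. Let $M$ be the list formed by $u$ and the rows moved from $\sigma$ to $Y'$. It is a $P_\sigma$-walk from $u$ with at most $k$ steps. Since $P_\sigma$ is doubly stochastic, the total weight, summed over $u$, of the lists containing a given row is $O(k)$. For $i\notin M$, the probability that $R_u(Y',\cdot)$ changes the value at $i$ is at most
\begin{align*}
2n\sum_{0<t<k}P_{Y'}^t(u,i)P_{Y'}^{k-t}(i,u)&\le4\sum_{t<k}\big(P_{Y'}^t(u,i)+P_{Y'}^t(i,u)\big)\\
&\le4k\sum_{w\in M}\sum_{s\le k}\big(P_\sigma^s(w,i)+P_\sigma^s(i,w)\big).
\end{align*}
For the last inequality, cut the walk at its last, respectively first, visit to $M$, and use that $Y'=\sigma$ outside $M$. Summing over the lists proves \eqref{flux}.

We now follow Boucheron, Lugosi and Massart \cite{BLM09}. Let $h=h(\cdot,B)$. By its definition, $|h(\sigma)-h(\sigma')|$ is at most the Hamming distance. By the minimax theorem, for each $\sigma$ there is a unit vector $\alpha\in\mathbb R_+^n$ with
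\[
\sqrt{h(\sigma)}-\sqrt{h(\sigma')}\le\sum_i\alpha_i\1_{\sigma(i)\ne\sigma'(i)}\quad\text{for all }\sigma'.
\]
So \eqref{flux} gives $\sum_{\sigma'}q(\sigma,\sigma')(h(\sigma)-h(\sigma'))_+^2\le Ck^4h(\sigma)$. Put $c=K^{368}$ and $\varphi(s)=\log\int e^{sh}d\mu_A$. For $|s|\le1/c$, \eqref{lsi} applied to $e^{sh/2}$ yields $s\varphi'-\varphi\le cs^2\varphi'$. Thus $(1/s-c)\varphi(s)$ is nonincreasing, and
\[
\varphi(s)\le\frac{s\,\mu_A(h)}{1-cs},\qquad-1/c\le s<1/c .
\]
Since $h=0$ on $B$, we get $\log\mu_A(B)+\varphi(1/(3c))\le\varphi(-1/c)+\varphi(1/(3c))\le0$. This is \eqref{hull}.

Finally we use the tensorization argument of \cite{Goz09,GRST17}. Inequalities \eqref{lsi} and \eqref{flux} hold for $\mu_A^{\otimes N}$ with the same constants, and hence so does \eqref{hull}. Let $\nu_1,\nu_2\ll\mu_A$ have masses in $N^{-1}\mathbb Z$, and let $B_i\subset S_n^N$ be the set of sequences with empirical law $\nu_i$. Given $x\in B_1$ and $p\in\mathcal P(B_2)$, let $p_\sigma$ be the average of the marginals of $p$ over the positions where $x$ equals $\sigma$. This kernel carries $\nu_1$ to $\nu_2$, so convexity gives $h(x,B_2)\ge N\widehat T_2(\nu_2|\nu_1)$. Therefore
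\[
\mu_A^{\otimes N}(B_1)\,\mu_A^{\otimes N}(B_2)\le\exp\big(-N\widehat T_2(\nu_2|\nu_1)/(3c)\big).
\]
Stirling's formula gives \eqref{transport} for rational $\nu_1,\nu_2$. The general case follows by lower semicontinuity.
\end{proof}

\section{Entropy of the marginals}

In this section we prove Proposition \ref{marg}. Let $\mu$ be the normalization of $\pi_G$, and let $\D$ be $\D_G(f)$ normalized in the same way. Put $\eta=L^{-10}$ and $k=3\lceil L^2\rceil$, and note that $1/\eta\le m\le e^L$.

A \emph{pinning} $\tau$ is a matching with at most $20L^3$ edges. We write $v\notin\tau$ if $\tau$ does not cover the column $v$. For a measure $\nu$ of mass $|\nu|$, let $\|f\|_\nu^2=\nu(f^2)/|\nu|$. Denote by $\mu(\tau)$ and $\mu(\tau,v)$ the probabilities of $\{\tau\subset X\}$ and $\{\tau\subset X,\ o=v\}$. Denote by $g(\tau)$ and $g(\tau,v)$ the norms of $f$ for the restrictions of $\mu$ to these events. Null events are omitted from all sums. By \eqref{psi},
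\[
\mathcal V:=\mu\big((f-g(\emptyset))^2\big)\le\Ent_\mu(f^2).
\]

The plan is to move the hole to a prescribed column along a random path. This nearly preserves the measure. The error is a mixture of measures with a few more pinned edges, which we treat recursively.

\subsection*{Moving the hole}
For a configuration $X$ and columns $x,y$, put $P_X(x,y)=a_{wx}$ if $y$ is occupied by the row $w$, and $P_X(x,o)=1/m$. This matrix is doubly stochastic, with entries at most $\eta$, and $\|P_X-J\|=\lambda(G)$. Hence
\begin{equation}\label{mix}
|mP_X^t(x,y)-1|\le m^{1-L}\le e^{-5L},\qquad t\ge k/3 .
\end{equation}

Fix $\tau$ and $v\notin\tau$. Call a walk of length $k$ from $o(X)$ \emph{clean} if its columns are distinct and avoid $\tau$, and \emph{dirty} otherwise. Define two measures on $\{\tau\subset X\}$ by
\[
\alpha(X)=m\mu(X)\sum_{\mathbf y\text{ clean},\ y_k=v}P_X(\mathbf y),\qquad
\beta(X)=m\mu(X)\1_{o=v}\sum_{\mathbf y\text{ clean}}P_X(\mathbf y).
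\]
After a choice among parallel edges, a clean walk is a sequence of moves $e_1,\dots,e_k$ from $X$ to some $X'$. The reversed sequence is clean for $X'$, and reversal preserves $\mu(X)\prod_ia_{e_i}$. This couples $\alpha$ with $\beta$. So $|\alpha|=|\beta|$, and
\[
|\alpha|\big(\|f\|_\alpha-\|f\|_\beta\big)^2\le\Gamma(\tau,v):=m\sum\mu(X)\,a_{e_1}\cdots a_{e_k}\big(f(X)-f(X')\big)^2,
\]
where the sum is over $X\supset\tau$ and clean sequences ending at $v$.

By \eqref{mix} and Lemma \ref{walk}, $\frac12m\mu(\tau,v)\le|\beta|\le m\mu(\tau,v)$ and $\frac12(\mu(\tau)-\mu(\tau,v))\le|\alpha|\le2\mu(\tau)$. This proves the first of the estimates
\begin{equation}\label{ratio}
\mu(\tau,v)\asymp\mu(\tau)/m,\qquad\mu(\tau+e)\asymp a_e\,\mu(\tau),
\end{equation}
where $e$ is any edge disjoint from $\tau$. For the second, note that
\[
\mu(\tau+e,v(e'))/a_e=\mu(\tau+e',v(e))/a_{e'}
\]
for two such edges that share a row and are not parallel. Thus $\mu(\tau+e)/a_e$ is constant along a row up to a bounded factor, and it remains to sum over that row.

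We need an elementary inequality. If $\nu=\nu_0+\sum_{i\ge1}\nu_i$ is a sum of positive measures and $|\nu_0|\ge c|\nu|$, then
\begin{equation}\label{elem}
|\nu|\big(\|f\|_{\nu_0}-\|f\|_\nu\big)^2\le\frac4{c^2}\sum_{i\ge1}|\nu_i|\big(\|f\|_{\nu_i}-\|f\|_\nu\big)^2 .
\end{equation}
To see it, apply the Cauchy--Schwarz inequality to the right side of
\[
|\nu_0|\big(\|f\|^2_{\nu_0}-\|f\|_\nu^2\big)=\sum_{i\ge1}|\nu_i|\big(\|f\|_\nu-\|f\|_{\nu_i}\big)\big(\|f\|_\nu+\|f\|_{\nu_i}\big).
\]

The measure $m\mu\1_{\tau\subset X,\,o=v}-\beta$ is the contribution of the dirty walks starting at $v$. By \eqref{mix}, the measure $(1+e^{-5L})\mu\1_{\tau\subset X}-\alpha$ is the contribution of the dirty walks ending at $v$, plus a positive remainder at most $2e^{-5L}\mu\1_{\tau\subset X}$. Split the remainder into point masses. Split the dirty contributions according to the walk $\mathbf y$ and to the pinning $\tau'$ formed by $\tau$ and the edges of $X$ at the columns of $\mathbf y$. These data determine the weight $P(\mathbf y)=P_X(\mathbf y)$, so each piece is $mP(\mathbf y)\mu\1_{\tau'\subset X,\,o=y_0}$. Now \eqref{ratio} and \eqref{elem} give
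\begin{multline}\label{basic}
\mu(\tau)\big(g(\tau,v)-g(\tau)\big)^2\le C\,\Gamma(\tau,v)+Ce^{-5L}\mu\big((f-g(\emptyset))^2\1_{\tau\subset X}\big)\\
+C\sum_{\mathbf y\text{ dirty},\,\tau'}P(\mathbf y)\,\mu(\tau')\big(g(\tau',y_0)-g_*\big)^2 .
\end{multline}
The last sum has two parts: walks starting at $v$, with $g_*=g(\tau,v)$, and walks ending at $v$, with $g_*=g(\tau)$.

\subsection*{Spread families}
Fix $p$ and a set of positions $I\subset\{1,\dots,p\}$. A \emph{family of length $p$} is a nonnegative weight $\kappa$ on the pairs $(\mathbf x,\tau)$, where $\mathbf x\in V^p$ and $\tau$ is a pinning whose columns are the $x_i$, $i\in I$. It is \emph{spread} if
\[
\sum_{(\mathbf x,\tau):\ \tau\subset X,\ x_i=x}\kappa(\mathbf x,\tau)\le1\qquad\text{for all }X,\ i\le p,\ x\in V .
\]
In particular $\sum_{\tau\subset X}\kappa\le m$. Given a position $i$, a family can be extended in three ways.
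\begin{enumerate}
\item[(E1)] Append a column $y$ to $\mathbf x$, multiplying the weight by $1/m$. If $i\in I$, one may use instead the factor $a_{wy}$, where $w$ is the row that $\tau$ matches to $x_i$.
\item[(E2)] Add to $\tau$ any edge $e$ at $x_i$ that is disjoint from $\tau$, keeping the weight.
\item[(E3)] Add any edge $e$ disjoint from $\tau$ and append $v(e)$, multiplying the weight by $a_{w(e)x_i}$.
\end{enumerate}
Extensions of spread families are spread. Indeed, for fixed $X$ there is at most one choice in (E2), and in the other cases the new column is drawn from $x_i$ by one of the doubly stochastic matrices $J$, $P_X^{\mathsf T}$, $P_X$. Moreover, the sum of $\kappa\mu(\tau)$ over the extensions of a given pair is at most its value for that pair. Let
\[
\A_p:=\sup\sum_{x_i\notin\tau}\kappa(\mathbf x,\tau)\,\mu(\tau)\big(g(\tau,x_i)-g(\tau)\big)^2,
\]
where the supremum is over spread families of length at most $p$ and positions $i$. By \eqref{ratio}, $\A_p\le Cm^2\mathcal V$.

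\begin{lemma}\label{edge}
If $\kappa'$ comes from a spread family of length at most $p$ by (E2) or (E3), then
\[
\sum\kappa'\,\mu(\tau+e)\big(g(\tau+e)-g(\tau)\big)^2\le C(m\D+\A_{p+2}).
\]
\end{lemma}

\begin{proof}
By Minkowski's inequality and \eqref{ratio}, the sum is at most
\[
C\sum\kappa'\,\mu(\tau)\,a_ea_{e'}\big(g(\tau+e)-g(\tau+e')\big)^2,
\]
where $e'$ runs over the edges of the row $w(e)$ disjoint from $\tau$. The weight $\kappa'$ depends on $e$ only through its endpoints. Two parallel edges can therefore be compared through a third edge of the row, not parallel to them and chosen according to its weight. So, at the cost of a constant, we may assume that $v:=v(e)$ and $v':=v(e')$ differ. Write the difference as
\[
[g(\tau+e)-g(\tau+e,v')]+[g(\tau+e,v')-g(\tau+e',v)]+[g(\tau+e',v)-g(\tau+e')].
\]

The first bracket contributes at most $C\A_{p+2}$, by (E1) applied to $\kappa'$. For the third, sum over the edges $e$ with given endpoints. The resulting family adds $e'$ by (E3), and then appends $v$ by (E1) if $\kappa'$ came from (E3). So this bracket also contributes at most $C\A_{p+2}$. The square of the middle bracket is at most the mean of $(f(X)-f(X^{e'}))^2$ given $\tau+e\subset X$ and $o=v'$. By \eqref{ratio}, its weight is at most $Cm\kappa'\mu(\tau+e,v')a_{e'}$. Since $X$ and $e'$ determine $v$, and $\kappa'$ is spread, it contributes at most $Cm\D$.
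\end{proof}

\begin{proof}[Proof of Proposition \ref{marg}]
Sum \eqref{basic} against a spread family of length $p\le15L^3$, with $v=x_i$. The second term gives at most $Ce^{-4L}\mathcal V$.

In $\Gamma$, bound $(f(X)-f(X'))^2$ by $k$ times the sum of the squared increments. Fix the rank of an increment, and the move $Z\to Z^e$ made at that rank. By reversibility, the weight of the sequence is $\mu(Z)a_e$ times the weight of a sequence of moves from $Z$ and that of a sequence from $Z^e$. Each of these sums to at most $1$. The latter determines $v$, and $\tau\subset Z$, so the corresponding sum of $\kappa$ is at most $1$. Hence $\sum\kappa\,\Gamma\le k^2m\D$.

Read a dirty walk from $v$, forwards or backwards as appropriate. Call a step \emph{old} if it reaches a column of $\tau$ or a column already read. The \emph{shape} of the walk records which steps are old, and the position in $\mathbf x$ or in the walk to which each of them returns. There are at most $(k(p+k))^q$ shapes with $q$ old steps, and $q\ge1$.

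Fix a shape, and bound the weight of each old step by $\eta$. In the forward case each other step is an extension (E3). In the backward case the shape tells which columns equal the hole $y_0$. We pin each of the others by (E2) when it is first read, and each step that is not old is then an extension (E1). In both cases $\kappa P(\mathbf y)\le\eta^q\kappa'$, where $\kappa'$ is a spread family of length at most $p+k$ obtained by successive extensions.

The difference $g(\tau',y_0)-g_*$ telescopes into at most $k+3$ terms, each of which places the hole or adds one edge. For each term, sum out the later extensions and use the definition of $\A$ or Lemma \ref{edge}. The shape contributes at most $Ck^2\eta^q(m\D+\A_{p+k+2})$. Since $k^3(p+k)\eta=O(1/L)$, summing over shapes gives
\[
\A_p\le Ck^2m\D+Ce^{-4L}\mathcal V+e^{-1}\A_{p+k+2}.
\]
Iterating $\lceil4L\rceil$ times, we find $\A_3\le CL^4m\D+Ce^{-2L}\mathcal V$.

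Finally, start from the family of length $1$ with $\tau=\emptyset$ and $\kappa=1$. Apply (E2), and then (E1) with the factor $1/m$. Lemma \ref{edge} and \eqref{ratio} give
\[
\sum_{e,v}\mu(\{e\},v)\big(g(\{e\},v)-g(\emptyset)\big)^2\le C(m\D+\A_3).
\]
Since $g(\{e\},v)^2/g(\emptyset)^2\le1/\mu(\{e\},v)\le n^{16}$, the proposition follows from \eqref{psi}.
\end{proof}

\section{Contraction of random stars}\label{secstars}

In this section we prove Proposition \ref{step}. Write $\pi=\pi_G$, $\D=\D_G(f)$ and $F=f^2$. Put
\[
\delta=L^{-10},\quad\rho=L^{-30},\quad e^{-T}=\rho\delta,\quad t_1=10L,\quad\theta_t=e^{-t}+\rho .
\]
We write $a(w,Z)$ and $a(U,v)$ for partial row and column sums.

\subsection*{The observation}
Let a configuration $X$ be given. Each column is declared a \emph{hub} independently with probability $\rho$, and the set $H$ of hubs is shown to an observer. At time $t$ there is a set $U_t$ of \emph{silent} rows and a set $S_t$ of \emph{free} columns, with $U_0=W$ and $S_0=V\setminus H$.

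For $t\le T$, a silent row $w$ announces a pair $(e,e')$ of its edges, with $v(e)\in S_t$ and $v(e')\in H$, at rate
\[
\frac{a_{e'}}{a(w,H)}\,\1_{X_w=e}+\frac{a_e}{a(w,S_t)}\,\1_{X_w=e'} .
\]
Thus a row sitting on a free column or on a hub speaks at rate $1$, and names its own edge together with a decoy. The observer is not told which is which. The row $w$ leaves $U_t$ and the column $v=v(e)$ leaves $S_t$. We call $v$ a \emph{satellite} of the hub $v(e')$, and $w$ its \emph{link}. If $X_w=e'$, we say that $v$ is \emph{claimed}. The row that occupies a claimed column stays silent forever.

For $t>T$, a silent row sitting on a free column announces its edge at rate $1$. This edge is then \emph{fixed}, and its endpoints leave $U_t$ and $S_t$. The process is stopped if a denominator vanishes at a time $t\le T$.

The \emph{history} $\omega$ consists of $H$ and the announcements with their times. Its law is $\Pb_X$. Let $\zeta_v\le\infty$ be the time at which $v\notin H$ leaves $S_t$. For a satellite $v$ with link $w$, put
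\[
y_v:=\frac{a(w,H)\,e^{-\zeta_v}}{a(w,S_{\zeta_v-})}.
\]

The history up to time $t$ defines a network $G_t$ on $W\cup V$. A link keeps its two edges $e$ and $e'$, with weights $1$ and $y_v$. A fixed row keeps its edge, with weight $1$. A silent row keeps its edges to the columns that are not fixed, and the weights of its edges to hubs are multiplied by $e^{-t\wedge T}$.

Let $\ell_t(\omega|X)$ be the density of this history. The reference measure $d\omega$ is the law of $H$, times counting measure on the announcements, times Lebesgue measure on their times. Put $\chi_t(v)=e^{-\zeta_v\wedge t}$ for $v\notin H$, and $\chi_t=1$ on $H$. For histories that have not been stopped,
\begin{equation}\label{bayes}
\pi(X)\,\ell_t(\omega|X)\,\chi_t(o(X))=c_t(\omega)\,\pi_{G_t}(X),
\end{equation}
where
\[
c_t(\omega)=\prod_v\chi_t(v)\prod_{\text{links}}\frac{a_ea_{e'}}{a(w,H)}\prod_{\text{fixed}}a_e .
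\]
Indeed, the density is the product of the rates of the announcements and of a factor $e^{-s}$ for each row, where $s$ is the time during which it could speak. This time is $\zeta_v\wedge t$ for a row on a column $v\notin H$. It is $\zeta_v$ for the link of $v$ if that link sits on the hub, and $t\wedge T$ for a silent row on a hub. This proves \eqref{bayes}.

Now delete the links and the fixed rows and columns, and merge each hub with its satellites. Multiply by $y_v$ the weights of the edges that ended at a satellite $v$. The result is a network $\bar G_t$ with rows $U_t$ and columns $S_t\cup H$.

Its configurations are in weight-preserving bijection with the configurations of $G_t$ whose hole is not a satellite. The reason is that a star has one more column than it has links, so it can receive at most one silent row. If that row takes the satellite $v$, then the link of $v$ takes the hub, and all other links take their satellites. We regard $f$ as a function on $\bar G_t$ through this bijection.

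Call a history \emph{good up to $t$} if it has not been stopped, and the following conditions hold at all times $s\le t$.
\begin{enumerate}
\item[(G1)] For all rows, columns and satellites, $a(w,H)\ge\rho/2$, $a(U_s,v)\le2\theta_s$ and $\rho/2\le y_v\le2\rho$.
\item[(G2)] After division by $\theta_s$ and multiplication of rows and columns by factors in $[1/2,2]$, the network $\bar G_s$ becomes a balanced network $G'_s$. It satisfies the hypotheses of Proposition \ref{marg} with $2L$ in place of $L$.
\item[(G3)] If $s=t_1$, then $G'_{t_1}$ has between $\rho m/2$ and $2\rho m$ columns, and satisfies the conditions on $G'$ in Proposition \ref{step}.
\end{enumerate}

The next lemma holds for every configuration $X$, and not only for typical ones. This is what allows us to treat arbitrary densities $F$.

\begin{lemma}\label{good}
For every configuration $X$ and every row $w$,
\begin{align}
\Pb_X(o\in H,\ \omega\text{ is not good up to }t_1)&\le e^{-8L},\label{good1}\\
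\E_X\big[\chi_{t_1}(o)\,\1_{w\in U_{t_1}}\big]&\le C\rho^2T^2 .\label{good2}
\end{align}
\end{lemma}

We first show how it implies the proposition.

\begin{proof}[Proof of Proposition \ref{step}]
Integrals in $d\omega$ are over the histories that are good up to the time considered. We begin with the Dirichlet forms, and show that
\begin{equation}\label{dir}
\int c_t\,\D_{\bar G_t}(f)\,d\omega\le C\D,\qquad\int c_{t_1}\D_{\bar G_{t_1}}(f)\,d\omega\le C\rho^2T^2\D .
\end{equation}

A move of $\bar G_t$ consists of at most three moves of $G_t$. First the hole may pass from a hub to a satellite. Then a silent row moves, with the same conductance as in $\bar G_t$. Then the hole may pass from a satellite to its hub. The moves of $\bar G_t$ that begin with a given move of the link of $v$ have total conductance $a(U_t,v)\le2\theta_t$ times the conductance of that move. By reversal, the same holds for those that end with a given move. Therefore
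\[
\D_{\bar G_t}(f)\le3\D_t^{\rm silent}+12\,\theta_t\,\D_t^{\rm link}.
\]
The two terms are the parts of $\D_{G_t}(f)$ in which a silent row moves, and in which a link moves into a hub.

By \eqref{bayes},
\[
\int c_t\D_t^{\rm silent}d\omega\le\sum_{X,e}\pi(X)a_e\big(f(X)-f(X^e)\big)^2\,\E_X\big[\chi_t(o)\1_{w(e)\in U_t}\big].
\]
This is at most $\D$, and at most $C\rho^2T^2\D$ at time $t_1$, by \eqref{good2}. Next, fix $X$ and an edge $e'$ at its hole. The probability that $o\in H$, that the history is good, and that $w(e')$ announces $e'$ as its decoy is at most $\rho\cdot2a_{e'}/\rho$. The weight of $e'$ in $G_t$ is then at most $2\rho$. So $\int c_t\D_t^{\rm link}d\omega\le4\rho\D$. Since $\theta_{t_1}\le2\rho$, this proves \eqref{dir}.

Consider the measure $\rho^{-1}\pi(X)\1_{o\in H}\Pb_X(d\omega)$, whose first marginal is $\pi$. By \eqref{bayes}, the conditional law of $X$ given the history up to $t$ is proportional to $\pi_{\bar G_t}\1_{o\in H}$. Let $M_t$ be the conditional mean of $F$. This is a bounded positive martingale, absolutely continuous between announcements. The drift of $M_t\log M_t$ is therefore
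\[
\sum_ir_i\,\psi(M_t^i,M_t),
\]
where $r_i$ is the conditional rate of the announcement $i$, and $M_t^i$ is the value of the martingale just after it. The rates at which a row $u$ speaks depend on $X$ only through $X_u$, and their sum is at most $1$. By convexity of $\psi(\cdot,M_t)$, the drift is at most the sum over $u\in U_t$ of the conditional entropies of $\E[F\mid X_u,\omega]$.

Conditioning on $o$ as well increases these entropies, and so does removing the factor $\1_{o\in H}$ afterwards. Also, $H$ depends on $X$ only through $o$, so the entropy of $M_0$ is at most $\Ent_\pi(\E[F\mid o])$. Stop the martingale at $t_1$, or earlier if the history ceases to be good. The chain rule gives
\begin{align*}
\Ent_\pi(F)\le{}&\Ent_\pi(\E[F\mid o])+\frac1\rho\int_0^{t_1}\!\!\int c_t\sum_{u\in U_t}\Ent_{\pi_{\bar G_t}}\big(\E[F\mid X_u,o]\big)\,d\omega\,dt\\
&+\frac1\rho\int c_{t_1}\Ent_{\pi_{\bar G_{t_1}}}(F)\,d\omega+\frac{e^{-8L}}\rho\Ent_\pi(F).
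\end{align*}
The last term accounts for the histories that are not good. For these we take $c$ equal to the $\pi$-average of $F$ in the definition of entropy, and use \eqref{good1}.

Apply Proposition \ref{marg} to $G$ for the first term, and to $G'_t$ for the second, using \eqref{gauge}. By (G1), $\bar G_t$ has $O(\theta_tm)$ columns. By \eqref{bayes}, $\int c_t\Ent_{\pi_{\bar G_t}}(F)\,d\omega\le\Ent_\pi(F)$. With \eqref{dir}, the first two terms are therefore at most
\[
C\rho^{-1}t_1\log n\,\big(L^4m\D+e^{-2L}\Ent_\pi(F)\big).
\]
By \eqref{gauge} and \eqref{dir}, the third term is at most $C\rho T^2m\D\sup\Lambda(G'_{t_1})$. Since $\log n\le e^L$, the multiples of $\Ent_\pi(F)$ can be absorbed in the left side. Finally, $C\rho T^2\le\sqrt{\rho/2}\le\sqrt{m'/m}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{good}]
Identify each row with the column that it occupies in $X$, and add a row with entries $1/m$ indexed by $o$. The matrix of $G$ becomes a doubly stochastic matrix $M=J+B$ indexed by $V$. Its entries are at most $\eta$, and $\|B\|=\lambda$. The rows and columns of $B$ have squared Euclidean norm at most $\eta$. Recall that $m\le e^L$. Let $\varepsilon=L^{-140}$, and let $D_Z$ be the diagonal projection onto $Z\subset V$.

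Say that $Z$ is \emph{regular of density $p$} if all entries of $M\1_Z$ and $M^{\mathsf T}\1_Z$ are $p+O(\varepsilon)$, and
\[
BD_ZB^{\mathsf T}\preceq pBB^{\mathsf T}+C\varepsilon I,\qquad B^{\mathsf T}D_ZB\preceq pB^{\mathsf T}B+C\varepsilon I .
\]
We use the matrix Bernstein inequality \cite{Tro12}. It states that if $Y_i$ are independent centered matrices with at most $m$ rows and columns, if $\|Y_i\|\le b$, and if $\sum\E Y_iY_i^{\mathsf T}$ and $\sum\E Y_i^{\mathsf T}Y_i$ have norm at most $s$, then
\[
\Pb\Big(\Big\|\sum Y_i\Big\|\ge x\Big)\le2m\exp\Big(-\frac{x^2}{2s+2bx/3}\Big).
\]
By this and Hoeffding's inequality, a set whose elements are chosen independently with probability $p$ is regular of density $p$, except with probability $e^{-L^3}$. For a nested family of such sets, discretize the density with mesh $\varepsilon$. All its members are then regular, except with probability $e^{-L^2}$. Adding or removing one element does not affect regularity, so we ignore the index $o$ in the inclusions below.

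\smallskip
\emph{The silent rows and the free columns.}
Realize the process with independent standard exponential variables $\tau_v,\tau'_v$ for $v\notin H$. The row on $v$ speaks at time $\tau_v$, if $v$ is still free. The column $v$ is claimed when the integral of its rate of being claimed reaches $\tau'_v$. Let $C_t$ be the set of claimed columns, and $H_t$ the set of hubs whose row is silent. Since these rows speak independently at rate $1$, we may assume that $H_t$ is regular of density $\rho e^{-t\wedge T}$. We may also assume that $H$ and all the sets
\begin{gather*}
S_t^+=\{v\notin H:\tau_v>t\},\qquad S_t^-=S_t^+\cap\{\tau'_v>2\rho T\},\\
C_t^\pm=\{v\notin H:\tau'_v\le(1\pm\delta)\rho\min(\tau_v,t,T)\}
\end{gather*}
are regular. The exceptional event has probability $O(e^{-L^2})$.

For $t\le T$, a free column $v$ is claimed at rate $\sum_{z\in H_t}M_{zv}/a(z,S_t)$. As long as these rates have not exceeded $2\rho$, we have $S_t^-\subset S_t\subset S_t^+$. Then $a(w,S_t)=e^{-t}(1+O(\rho T))$, and the rates are in fact $\rho(1+O(\rho T))$. These estimates therefore hold up to time $T$, and the process is not stopped. It follows that, at all times,
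\[
S_t^-\subset S_t\subset S_t^+,\qquad C_t^-\subset C_t\subset C_t^+,\qquad y_v=\rho(1+O(\delta)).
\]
The sets $C_t^\pm$ have density $\rho(1-e^{-t\wedge T})(1+O(\delta))$. Since $U_t$ is the disjoint union of $S_t$, $C_t$ and $H_t$,
\begin{equation}\label{U}
a(U_t,v)=\theta_t(1+O(\delta)),\qquad b_t^2:=\|D_{U_t}B\|^2\le(1+O(\delta))\theta_t\lambda^2+C\varepsilon .
\end{equation}
This proves (G1).

Call $v$ \emph{rare} if $v\in H$, or $\tau'_v\le2\rho T$, or $\tau_v>t_1$. Columns are rare independently, with probability at most $4\rho T$. Outside the exceptional event, a row of $U_{t_1}$ occupies a rare column, and $\chi_{t_1}(o)=e^{-t_1}$ unless $o$ is rare. This proves \eqref{good2}.

\smallskip
\emph{Row and column sums.}
Let $O_t$ be the set of unclaimed satellites. Condition on everything except the hubs $z(v)$ to which they are attached. These choices do not affect $U_t$, $S_t$ or $y_v$. They are independent, with $\Pb(z(v)=z)=M_{vz}/a(v,H)$. The number of unclaimed satellites of a given hub at time $t$ has mean $\rho^{-1}(1-e^{-t\wedge T}+O(\delta))$. By Bernstein's inequality it is within $\delta/\rho$ of its mean, for all hubs and all of the at most $m$ announcement times, except with probability $e^{-L^2}$. Each hub has at most one claimed satellite.

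The matrix of $\bar G_t$ is $D_{U_t}M\Phi$, where $\Phi$ has the following columns, written in the standard basis $(\mathbf e_v)$:
\[
\mathbf e_v\quad(v\in S_t),\qquad e^{-t\wedge T}\mathbf e_z+\sum_{v\text{ satellite of }z}y_v\mathbf e_v\quad(z\in H).
\]
Each has sum $1+O(\delta)$. By \eqref{U}, the column sums of $\bar G_t$ are $\theta_t(1+O(\delta))$, and its entries are at most $2\eta$. By regularity its row sums are
\[
e^{-t}+\rho e^{-t\wedge T}+\rho(1-e^{-t\wedge T})+O(\delta\theta_t)=\theta_t(1+O(\delta)).
\]

\smallskip
\emph{The gap persists.}
As $J$ has rank one, $s_2(D_{U_t}M\Phi)\le\|D_{U_t}B\Phi\|$. If $Z$ is contained in a regular set of density $p$, then $\|D_{U_t}BD_Z\|^2\le pb_t^2+C\varepsilon$. The block of free columns thus has squared norm at most $e^{-t}b_t^2+C\varepsilon$.

The block of $\Phi$ indexed by hubs is $e^{-t\wedge T}D_H+\Psi$. The columns of $\Psi$ have disjoint supports, so $\|\Psi\|^2\le\rho(1+O(\delta))$. The corresponding block of $D_{U_t}B\Phi$ has squared norm at most
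\[
\big(1+3e^{-t\wedge T}+O(\delta)\big)(\rho b_t^2+C\varepsilon).
\]
Add the two bounds, and use $\rho e^{-t\wedge T}\le\delta\theta_t$ and \eqref{U}. We get
\[
\theta_t^{-1}\|D_{U_t}B\Phi\|\le(1+O(\delta))\lambda+O(\sqrt\varepsilon/\rho).
\]
Lemma \ref{scale} now balances $\theta_t^{-1}\bar G_t$ with factors $1+O(\delta L)$. In passing from $G$ to $G'_t$, each surviving edge weight is multiplied by at least $\rho/16\ge(2\rho)^2\ge1/n$. This proves (G2), the condition on $a_*(G')$, and the second bound in \eqref{newl}.

\smallskip
\emph{The gap improves.}
Assume now that $o\in H$, and let $t=t_1$. Except with probability $me^{-t_1}\le e^{-9L}$, no column is free. Then $m'=|H|=\rho m(1+O(\delta))$. We drop the index $t$. We have $\theta=\rho(1+O(\delta))$ and $b\le\sqrt\rho\,(\lambda+O(\delta))$.

Write $\Phi=e^{-T}D_H+\Psi_C+\Psi_O$, separating the claimed and the unclaimed satellites. The first two terms have norm $O(\rho)$, so they contribute $O(\sqrt\rho)$ to $\rho^{-1}\|D_UB\Phi\|$. The matrix $\rho^{-1}D_UB(\Psi_O-\E\Psi_O)$ is a sum of independent centered terms indexed by $v\in O$, each of norm $O(\sqrt\eta)$. Its two variances are $O(b^2)$ and $O(\eta/\rho)$, hence $O(\rho)$. So its norm is at most $\delta$, except with probability $e^{-L^2}$.

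Finally, $\E\Psi_O=D'MD_H$, where $D'$ is diagonal, equal to $1+O(\delta)$ on $O$ and to $0$ on the other $O(\delta m)$ columns. Since $BJ=0$,
\begin{align*}
\|D_UBD'MD_H\|&\le b\,\|D'\|\,\|BD_H\|+b\,\|(D'-I)JD_H\|\\
&\le\rho\big(\lambda^2+O(\sqrt\delta)\big).
\end{align*}
This proves the first bound in \eqref{newl}.

\smallskip
\emph{The entries stay small.}
Let $x$ be a row of the matrix of $G$. Choose $x=x'+x''$ with $x',x''\ge0$ and $N_L(x)=L^{11}\|x'\|_2+\|x''\|_1$. Let $\Phi_0$ be the zero-one matrix that assigns the satellites to their hubs. The corresponding row of $G'_{t_1}$ has norm at most
\[
(1+O(\delta L))\big(\delta N_L(x)+\|x''\|_1+N_L(x'\Phi_0)\big).
\]

The claimed satellites go to distinct hubs, so their contribution to $x'\Phi_0$ has Euclidean norm $\|x'\1_C\|_2$. The contribution of the others has total variance at most $\|x'\1_O\|_2^2$. Its mean has Euclidean norm at most
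\[
r:=(1+\delta)\rho^{-1}\|x'M\|_2\le(1+\delta)\rho^{-1}\big(\lambda\|x'\|_2+m^{-1/2}\big).
\]
Hence $\E N_L(x'\Phi_0)\le L^{11}\,\E\|x'\Phi_0\|_2\le L^{11}(\|x'\|_2+r)$.

Since $N_L\le\|\cdot\|_1$, changing $z(v)$ changes $N_L(x'\Phi_0)$ by at most $2x'_v$. By the bounded differences inequality, $N_L(x'\Phi_0)$ exceeds its mean by more than $L\|x'\|_2\le\delta N_L(x)$ with probability at most $e^{-L^2/2}$. A union bound over the rows gives \eqref{newe}. This proves (G3), and adding up the exceptional probabilities gives \eqref{good1}.
\end{proof}

\section{Appendix}

\begin{proof}[Proof of Lemma \ref{scale}]
We look for entries $a_{wv}e^{z_w-z_v}$. Let $F(z)$ be the vector formed by the excesses of the row sums and the deficits of the column sums, relative to their targets. Its coordinates sum to zero. For $\|z\|_\infty\le1$ we have, in the supremum norm,
\[
F(z)=F(0)+\Delta z+O(\|z\|_\infty^2),\qquad F(0)=O(\xi),
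\]
where $\Delta$ is the Laplacian of the weighted bipartite graph. The second smallest eigenvalue of $\Delta$ is at least $1-s_2-\xi\ge(\log m)/(2L)$. On vectors of sum zero, the norm of $e^{-t\Delta}$ from $\ell_\infty$ to $\ell_\infty$ is therefore at most $\min(1,\sqrt{2m}\,m^{-t/(2L)})$. Integrating in $t$, the norm of $\Delta^{-1}$ is $O(L)$. So $z\mapsto z-\Delta^{-1}F(z)$ preserves the set of vectors of sum zero with $\|z\|_\infty\le C\xi L$. Brouwer's theorem gives a zero of $F$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{walk}]
Each step enters $Z$ or a previous state with probability at most $(k+|Z|)\eta$, which proves (1). For (2), the walks with $y_i=y_j$, $i<j$, have weight
\[
\sum_zP^i(x,z)\,P^{j-i}(z,z)\,P^{k-j}(z,y).
\]
One of the three exponents is at least $k/3$, and the corresponding factor is at most $2/m$. If it is the first or the last, bound the middle factor by $\eta$ and sum the remaining one. If it is the middle one, the other two sum to $P^{k-j+i}(x,y)\le\eta$, because $(i,j)\ne(0,k)$. In the same way, the walks that visit a given $z\in Z$ at a given time have weight at most $2\eta/m$. Sum these bounds.
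\end{proof}

\begin{proof}[Proof of Lemma \ref{crude}]
Call a pair $(w,v)$ \emph{heavy} if $a_{wv}\ge m^{-4}$. Let $X$ be a configuration, and $P_X$ the matrix of Section 3. If $o\in Z\ne V$, then
\[
\sum_{x\in Z,\ y\notin Z}P_X(x,y)\ge(1-\lambda(G))\,\frac{|Z|(m-|Z|)}m\ge\frac14 .
\]
So every column can be reached from $o$ by a path of heavy steps. Following a shortest path, any given row can be made to move within $m$ heavy moves. After at most $m^2$ such moves every row has moved, and sits on a heavy pair.

Any two matchings made of heavy pairs are connected by heavy moves. Indeed, they differ by a path between their holes, which can be followed, and by cycles. To flip a cycle, follow a shortest heavy path until a row $w$ of the cycle has moved. Move the other rows of the cycle to their targets in turn, then move $w$ to its target, and retrace the rest of the path. This takes at most $3m$ moves.

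Thus one fixed assignment of columns to rows can be reached from every configuration by $s\le4m^2$ heavy moves in which every row takes part. The chain with rates $a_e$ makes exactly these moves in unit time with probability at least $e^{-1}m^{-4s}/s!\ge e^{-m^3}$. Given this event, the final choices among parallel edges are independent and proportional to the weights, whatever the initial state. By Doeblin's argument the spectral gap is at least $e^{-m^3}$. Each configuration has probability at least $n^{-14m}$, so by \eqref{psi} the entropy of $f^2$ is at most $Cm\log n$ times the variance of $f$. The lemma follows.
\end{proof}

\end{document}
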